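\documentclass[onecolumn,nofootinbib]{revtex4-1}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{Liouville field theory at all temperatures and the ground-state energy\\ of the 2D Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mapping between Liouville field theory and a thermal particle in the 2D Gaussian free field is extended from the Gibbs measure to its joint statistics with the free energy. It is proved for the lattice model at every temperature, including the glassy phase and $T=0$. On a flat torus of any shape, with no confining potential, the mapping is then solved for the mean and the variance of the free energy. Up to a shape-independent term, the mean is a single integral of the theta function of the torus. At $T=0$ these results give the mean and the variance of the minimum of the periodic field. The hexagonal torus has the highest mean free energy at every temperature.
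\end{abstract}
\maketitle

A particle in a log-correlated random potential (a log-REM) is one of the simplest disordered systems with a glassy phase \cite{DS,CLD}. Its free energy has a universal expansion in the system size, followed by a random term of order one that depends on the geometry. At zero temperature this term is the fluctuating part of the minimum of the potential. Its law is known when the particle lives on a circle or an interval \cite{FB,FLR,Remy}. For the basic example, the 2D Gaussian free field (GFF) itself, the limit law is known to exist \cite{BDZ,BL}, but to our knowledge none of its moments has been computed.

The natural tool in 2D is Liouville field theory (LFT). Following \cite{KMT,CLD}, Cao, Le Doussal, Rosso and Santachiara \cite{Cao} identified the averaged Gibbs measure of the GFF in a logarithmic potential with an LFT correlation function. Their derivation applies at high temperature. Their prediction for the position of the minimum relies on replica symmetry breaking (RSB) or on the freezing-duality conjecture of \cite{FLR}. They left the free energy distribution open, and asked whether a field theory describes the glassy phase. A sequel \cite{Cao2} included negative moments of the partition function in the high-temperature mapping and found their scaling exponents.

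Since then, LFT with $c>25$, constructed in \cite{DKRV,DRV}, has been solved rigorously \cite{KRV,GKRV}. Freezing has been proved in planar domains \cite{MRV,BL,BGL}. These freezing theorems express the limits through a random measure, the critical Gaussian multiplicative chaos, and do not compute the law of its mass. The critical chaos of the periodic field, and its relation to the lattice field, also appear in the recent limit law for the cover time of the torus \cite{Zhou}.

This Letter has two results. The first is a mapping to LFT that holds at all temperatures and includes the free energy, Eq.~\eqref{eq:main}. It is proved from the planar limit theorems, without replicas. The second and main one is its explicit solution for the periodic GFF with no potential, Eqs.~\eqref{eq:mean} and \eqref{eq:var}. This requires carrying the conformal bootstrap to the boundary value $c=25$, and to zero charge, where the LFT correlation function diverges. Full proofs are in the Supplementary Material (SM).

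\textit{Set up}-- Fix $\tau$ with $y=\operatorname{Im}\tau>0$. Take $\mathbb{Z}^2\subset\mathbb{C}$ modulo two lattice vectors $L$ and $L\tau_L$, with $L\to\infty$ and $\tau_L\to\tau$. There are $M$ sites. We rescale the spacing to $\epsilon=M^{-1/2}$, so that the limit is the flat torus of modulus $\tau$ and unit area. The GFF has weight $\exp[-\frac1{16\pi}\sum_{\langle zz'\rangle}(\phi(z)-\phi(z'))^2]$, with $\sum_z\phi(z)=0$. Its covariance obeys the standard estimate $K_M(z)=-4\ln\max(|z|,\epsilon)+O(1)$. Away from $0$ it converges locally uniformly to the Green function $K$, which satisfies $\int K=0$ and
\begin{equation}
K(z)=-4\ln|z|-2\ln\left(4\pi^2y|\eta|^4\right)+o(1),\qquad z\to0, \label{eq:K}
\end{equation}
where $\eta=\eta(\tau)$ is the Dedekind function.

For $\beta=1/T\in(0,\infty]$, put $b=\min(1,\beta)$ and $Q=b+b^{-1}$. We allow a potential with charges $a_j$ at distinct points $z_j$:
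\begin{equation}
U(z)=-\sum_j a_jK_M(z-z_j),\qquad a_j<Q/2,\qquad A=\sum_ja_j\ge0. \label{eq:U}
\end{equation}
The free energy and the Gibbs average of a function $g$ are
\begin{equation}
F=-T\ln\sum_z e^{-\beta(\phi(z)+U(z))},\qquad p_\beta(g)=\sum_z g(z)\,e^{-\beta(\phi(z)+U(z)-F)}.
\end{equation}
At $T=0$, $F$ is the minimum of $\phi+U$ and $p_\infty$ is the point mass at its position. We centre $F$ by
\begin{equation}
f_M=-Q\ln M+\varkappa\ln\ln M+c_\beta,
\end{equation}
with $\varkappa=0,\frac12,\frac32$ for $\beta<1$, $\beta=1$, $\beta>1$ respectively. The constant $c_\beta$ is fixed in SM~A.1 and depends on neither $\tau$ nor $U$. For $\beta<1$ it is
\begin{equation}
c_\beta=\beta^{-1}\ln\mu_\beta-\beta(2\gamma_E+\ln8),\qquad \mu_b=\frac{b^{2b^2}\,\Gamma(1-b^2)}{\pi\,\Gamma(1+b^2)}, \label{eq:mu}
\end{equation}
where $\gamma_E$ is Euler's constant.

\textit{Connection to LFT at all temperatures}-- The LFT action on the torus is $\int[\frac1{16\pi}(\nabla\varphi)^2+\mu_be^{-b\varphi}]\,\dif^2z$, the central charge is $c=1+6Q^2$, and the vertex operators are $\V_a=e^{-a\varphi}$. Write $\varphi=\varphi_0+\phi$ with $\varphi_0$ constant. The interaction is defined by the chaos measure
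\begin{equation}
\M_b=\mu_b\lim_{r\to0}r^{2b^2}e^{-b\phi_r(z)}\dif^2z\quad(b<1),\qquad \M_1=\lim_{b\uparrow1}\M_b, \label{eq:chaos}
\end{equation}
where $\phi_r$ is the average of the continuum field over a circle of radius $r$. The second limit is a constant multiple of the critical chaos \cite{APS}.

Let $\M^U=e^{-bU}\M_b$, with $K$ in place of $K_M$, and let $\V_b[g]=\mu_b\int g\,\V_b\,\dif^2z$. We divide correlation functions by their free-field factor, that is, by the free boson partition function times $\overline{\prod_je^{-a_j\phi(z_j)}}$. After completing the square, the functional integral reads \cite{DKRV,DRV,Cao}
\begin{equation}
\Big\langle\prod_j\V_{a_j}(z_j)\prod_{i=1}^k\V_b[g_i]\Big\rangle_b=\int_{\mathbb R}\dif\varphi_0\,e^{-(A+kb)\varphi_0}\,\overline{\exp\left(-e^{-b\varphi_0}\M^U(1)\right)\prod_{i=1}^k\M^U(g_i)}. \label{eq:corr}
\end{equation}

Our first result is that for every $\beta\in(0,\infty]$ and all continuous $g_1,\dots,g_n$, with $n+A>0$,
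\begin{equation}
\lim_{M\to\infty}\overline{e^{A(F-f_M)}\prod_{i=1}^np_\beta(g_i)}=\frac{\beta}{\Gamma(n+A/\beta)}\sum_{\Pi}\Big\langle\prod_j\V_{a_j}(z_j)\prod_{B\in\Pi}d_{|B|}\,\V_b\Big[\prod_{i\in B}g_i\Big]\Big\rangle_b. \label{eq:main}
\end{equation}
The sum runs over the partitions $\Pi$ of $\{1,\dots,n\}$ into blocks $B$, and $d_l=\frac b\beta\prod_{i=1}^{l-1}(i-\frac b\beta)$. At $T=0$ the right side is read as its $\beta\to\infty$ limit.

For $\beta\le1$ only the partition into singletons contributes, and $A=0$ gives the mapping of \cite{Cao} with its normalisation. For $\beta>1$ every term is a correlation function of the $c=25$ theory, and the temperature enters only through explicit coefficients. In this sense LFT does describe the glassy phase. For example, $A=0$ and $n=2$ give $(1-T)\overline{p_1(g_1g_2)}+T\,\overline{p_1(g_1)p_1(g_2)}$, which is the RSB prediction of \cite{Cao}.

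Eq.~\eqref{eq:main} with $A=0$ also holds in the planar geometry of \cite{Cao}. There $U=\sum_j4a_j\ln|z-z_j|$ with $a_j<Q/2<\sum_ja_j$, and the correlation functions carry an extra charge $Q-\sum_ja_j$ at infinity (SM~A.5).

\textit{Torus one-point function}-- From now on $F$ is the free energy with $U=0$. Weighting the disorder by $e^{-a\phi(0)}$ creates the potential \eqref{eq:U} with a single charge $a$. So \eqref{eq:main} with $n=0$ gives, for $0<a<Q/2$,
\begin{equation}
\lim_{M\to\infty}e^{-a^2K_M(0)/2}\;\overline{e^{a(F-\phi(0)-f_M)}}=\frac{S(a)}{\Gamma(1+aT)},\qquad S(a)=a\,\langle\V_a(0)\rangle_b. \label{eq:pinned}
\end{equation}
Here $F-\phi(0)$ is the free energy of the field pinned at one site. The prefactor subtracts its divergent Gaussian part.

To evaluate $S$, let $q=e^{2\pi i\tau}$ and let $\E[\,\cdot\,]=\sqrt y\int_{\mathbb R}\dif P\,e^{-\pi yP^2}(\,\cdot\,)$ be a Gaussian average over the Liouville momentum. Let $Y(x)=\Upsilon_b(x)/x$, with $\Upsilon_b$ the special function of the DOZZ formula, and let $H(q)$ be the reduced torus conformal block defined by \eqref{eq:rec}. Then
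\begin{align}
S(a)&=(4\pi^2y)^{aQ}\,|\eta|^{4a^2}\;\E\left[\frac{P^2}{P^2+a^2}\,J(a,P)\right], \label{eq:S}\\
J(a,P)&=\frac{Y(0)Y(2a)}{Y(a)^2}\,\frac{Y(iP)Y(-iP)}{Y(a+iP)Y(a-iP)}\,H(q)H(\bar q).\nonumber
\end{align}
For $b<1$ this is the bootstrap theorem of \cite{GKRV} in our normalisation. We prove that it persists at $b=1$ for small $a$, and that it can be expanded at $a=0$. Both steps use a bound on the block that is uniform in $P$ and $b$ (SM~B).

\textit{Mean and variance of the free energy}-- The one-point function has a pole at $a=0$, whose residue is the free-field contribution \cite{BK}. The next two Laurent coefficients give the mean and the variance of $F$. The reason is that $\overline{\phi(z)F}$ does not depend on $z$, while $\sum_z\phi(z)=0$. So $\phi(0)$ and $F$ are uncorrelated, and $\phi(0)$ drops out of \eqref{eq:pinned} up to order $a^2$.

At first order in $a$, the contributions of the structure constant and of all Virasoro descendants combine into the theta function
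\begin{equation}
\theta_\tau(t)=\sum_{m,n\in\mathbb Z}\exp\left(-\pi t\,|n+m\tau|^2/y\right).
\end{equation}
We obtain, for every $T\ge0$ and every $\tau$,
\begin{equation}
\boxed{\;\lim_{M\to\infty}\left(\overline F-f_M\right)=\gamma_ET+Q(\ln\pi-\gamma_E)-\int_0^\infty\frac{b\,\dif t}{b^2+t}\left[\theta_\tau(t)-1-\frac1t\right].\;} \label{eq:mean}
\end{equation}
The variance contains no lattice constant. Write $\ln J=a\,j_1(P)+\frac12a^2j_2(P)+O(a^3)$; the functions $j_1,j_2$ are the explicit series \eqref{eq:j1} and \eqref{eq:j2}. Then
\begin{equation}
\boxed{\;\lim_{M\to\infty}\Var F=8\ln|\eta|+(4\pi-\pi^2)y+\E j_2+\left[\E j_1^2-(\E j_1)^2\right]+2\pi\sqrt y\left[\E j_1-j_1(0)\right]-\frac{\pi^2T^2}6.\;} \label{eq:var}
\end{equation}
Several consequences follow.

(i) At $T=0$ these are the mean and the variance of the minimum of the periodic GFF. For the square torus, summing the leading terms of the series by hand gives approximately $-2.11$, $2.70$, $-1.46$, $0.43$ and $3.61$ for the first five terms of \eqref{eq:var}. So $\Var(\min\phi)$ tends to about $3.17$.

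(ii) The shape enters \eqref{eq:mean} only through $-\theta_\tau$, integrated against a positive weight. For each $t>0$, $\theta_\tau(t)$ is minimised by the hexagonal lattice and by no other \cite{Montgomery}. Hence the hexagonal torus has the strictly highest mean free energy at every temperature, and the shallowest mean minimum.

(iii) Because $\theta_\tau(1/t)=t\,\theta_\tau(t)$, the integral in \eqref{eq:mean} is invariant under $b\to1/b$. It also stays at its $b=1$ value throughout the glassy phase. This proves an instance of the freezing-duality conjecture in 2D.

(iv) At $T=1$ the two formulas give the mean and the variance of $-\ln\M_1(1)$. The logarithm of this critical mass is, up to normalisation, the random shift in the cover-time law of \cite{Zhou}.

\textit{Analytical tests}-- Two independent checks are available; neither is used in the proofs. The first is the high-temperature expansion. Let $Z_W=\int:\!e^{-b\phi}\!:\dif^2z$ be the Wick-ordered partition function, and let $E_k=\sum_{(m,n)\ne0}(\pi|n+m\tau|^2/y)^{-k}$. Eq.~\eqref{eq:mean} gives the asymptotic series
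\begin{equation}
\overline{\ln Z_W}\simeq\ln\frac{\Gamma(1+b^2)}{\Gamma(1-b^2)}+2\gamma_Eb^2+\sum_{k\ge2}(-1)^{k-1}(k-1)!\,b^{2k}E_k. \label{eq:highT}
\end{equation}
With $G=K/2$, $D_l=\int G^l$ and $C_{211}=\int G^2\,(G*G)$, a direct Wick expansion gives
\[
\overline{\ln Z_W}\simeq-b^4E_2+b^6\left(\tfrac83E_3-\tfrac23D_3\right)+b^8\left(8C_{211}-\tfrac13D_4+E_2^2-12E_4\right)+\dots
\]
The two agree by the identities $D_3=E_3+\zeta(3)$ and $D_4=24C_{211}+3E_2^2-18E_4$, known from string perturbation theory \cite{DGV}.

The second check is the long torus, $y\to\infty$. The field is then dominated by $\sqrt{8\pi y}$ times a zero-mean Brownian bridge. The maximum of that bridge has the Airy distribution \cite{MC}, with mean $\sqrt{\pi/8}$ and variance $\frac5{12}-\frac\pi8$. This predicts a mean $-\pi\sqrt y$ and a variance $(\frac{10\pi}3-\pi^2)y$. These are the leading terms of \eqref{eq:mean} and \eqref{eq:var}.

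\textit{Conclusion}-- The mapping to LFT holds at every temperature and includes the free energy. It yields the first two cumulants of the ground-state energy of the periodic 2D GFF. Three things are not obtained here. We do not evaluate the shape-independent lattice constant $c_\beta$ for $\beta\ge1$. We do not compute higher cumulants of $F$, because $F$ and $\phi(0)$ no longer separate in \eqref{eq:pinned} at order $a^3$. Finally, at $c=25$ we prove the bootstrap formula only for the torus one-point function at small charge; the other correlation functions are understood as the functional integrals \eqref{eq:corr}.

\section*{Supplementary Material}

Section A proves the mapping \eqref{eq:main}. Section B proves \eqref{eq:S}. Section C derives \eqref{eq:mean} and \eqref{eq:var}. The letters $C,C',c_1$ denote positive constants whose values may change.

\subsection*{A. The mapping}

\subsubsection*{A.1 Known results}

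For $g\ge0$ define
\[
\|g\|=\Big(\sum_z\big[g(z)\,e^{f_M-\phi(z)}\big]^\beta\Big)^{1/\beta},
\]
with a maximum in place of the sum when $\beta=\infty$. Thus $\|e^{-U}\|=e^{f_M-F}$. For $\beta=\infty$ we read $\exp(-x^\beta)$ as the indicator of $x\le1$. The statement we need is
\begin{equation}
\overline{\exp\left(-\|g\|^\beta\right)}\;\longrightarrow\;\overline{\exp\left(-\M_b(g^b)\right)}. \label{eq:laplace}
\end{equation}
It determines the joint limit law of several norms, because $\sum_i\|g_i\|^\beta=\|(\sum_ig_i^\beta)^{1/\beta}\|^\beta$, and similarly for maxima.

We use two published results on the GFF $\phi^D$ with zero boundary values in a rectangle $D$.

(a) \emph{There is a constant $c_\beta$, independent of $D$, such that \eqref{eq:laplace} holds for $\phi^D$ on the lattice of spacing $M^{-1/2}$, for every continuous $g\ge0$ with compact support in $D$.} The cases are as follows.
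\begin{itemize}
\item For $\beta\le1$, the rescaled Boltzmann weights converge in law to a multiple of the chaos. See \cite[Thm.~5.12]{RV} for $\beta<1$, and \cite[Thm.~5.13]{RV} and \cite{BGL} for $\beta=1$.
\item For $1<\beta<\infty$, they converge to a $1/\beta$-stable random measure whose intensity is a multiple of the critical chaos \cite{BL}.
\item For $\beta=\infty$, the positions and centred values of the local minima converge to a Poisson process of intensity proportional to $\M_1(\dif z)\,e^E\dif E$ \cite{BL}.
\end{itemize}
In the last two cases the intensity is identified with the critical chaos in \cite{BL2,BGL}. The field in these papers is $-\phi/\sqrt{2\pi}$, and $c_\beta$ absorbs the multiplicative constants. The value \eqref{eq:mu} follows from $\overline{\phi^D(z)^2}=2\ln M+4\ln\mathrm{rad}_D(z)+2(2\gamma_E+\ln8)+o(1)$, where $\mathrm{rad}_D$ is the conformal radius \cite{BGL}.

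(b) \emph{As $b\uparrow1$, the measure $\M_b$ built from $\phi^D$ converges weakly, in probability, to a constant multiple of the critical chaos} \cite[Thm.~1.1]{APS}. Here we used $\mu_b\sim1/[2\pi(1-b)]$. The periodic field is locally $\phi^D$ plus a continuous function, so (b) also holds on the torus.

Translation invariance gives, for all $b\le1$,
\begin{equation}
\overline{\widehat\M(g)}=\int g\,\dif^2z,\qquad\text{where }\widehat\M=\M_b/\M_b(1). \label{eq:unif}
\end{equation}

\subsubsection*{A.2 From the rectangle to the torus}

Cut the torus along a horizontal and a vertical lattice segment so that an open rectangle $D$ remains. The Markov property gives
\[
\phi=\phi^D+h-X.
\]
Here $X$ is the spatial mean of $\phi^D$, and $h$ is independent of $\phi^D$ and harmonic in $D$. The covariance of $h$ is that of $\phi$ minus that of $\phi^D-X$. It is therefore locally bounded in $D$ and converges off the diagonal. By harmonicity, $h$ converges in law to its continuum analogue, uniformly on compact subsets of $D$.

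Let $u(z)=\overline{X\phi^D(z)}$, which also converges locally uniformly. Completing the square gives, for real $s$,
\[
\overline{e^{sX}\exp(-\|g\|_D^\beta)}=e^{s^2\overline{X^2}/2}\;\overline{\exp(-\|ge^{-su}\|_D^\beta)},
\]
where the index $D$ refers to the field $\phi^D$. By (a), and by the same identity in the continuum, this tends to $\overline{e^{sX}\exp(-\M_b^D(g^b))}$. So the convergence in (a) is joint with that of $X$.

Now condition on $h$ and apply this to $ge^{-h}$. Since $\|g\|=e^X\|ge^{-h}\|_D$ and $\M_b=e^{-b(h-X)}\M_b^D$ in $D$, we obtain \eqref{eq:laplace} on the torus for $g$ compactly supported in $D$.

\subsubsection*{A.3 Singularities and the cut}

We first show that for a square $B$ of small side $r\ge\epsilon$, and for $0<s<1/(2Q)$,
\begin{equation}
\overline{\|1_B\|^s}\le C_s\,r^{2Qs-Cs^2}\quad\text{uniformly in }M. \label{eq:box}
\end{equation}
The first step is a comparison of scales in the style of Dekking and Host \cite{DH}. Let $F_n$ be the free energy of a Dirichlet square with $n$ sites per side. Take a Dirichlet square of side $n'=2^{k+2}n$, and place $4^k$ separated squares of side $n$ in its central half. In them the field is the sum of independent Dirichlet fields and an independent centred Gaussian field $h'$.

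Select the small square whose Dirichlet field has the lowest free energy $F_*$, and let $p_*$ be its Gibbs measure. The free energy is concave in the field, so that of the central half is at most $F_*+p_*(h')$. Given the Dirichlet fields, $p_*(h')\le0$ with probability at least $\frac12$. By (a), there is a $t_0$ independent of $n'$ such that the central free energy is below $f_{n'^2}-t_0$ with probability at most $\frac14$. Therefore
\[
\left[1-\mathrm{Prob}(F_n<f_{n'^2}-t_0)\right]^{4^k}\ge\tfrac12,
\]
and this probability is at most $4^{-k}$. Since $f_{n^2}-f_{n'^2}\le Q(k+2)\ln4$, we get
\begin{equation}
\mathrm{Prob}(f_{n^2}-F_n>t)\le Ce^{-t/Q}\quad\text{uniformly in }n. \label{eq:tail}
\end{equation}

On the torus, let $2B$ and $3B$ be concentric dilates of $B$, and write $\phi=\phi^{3B}+h''$ with $h''$ harmonic in $3B$. On $2B$, $h''$ is an average of $\phi$ over the boundary of $3B$ with weights $O(\epsilon/r)$. So its variance is at most $C\ln(1/r)$. Harmonicity bounds $\max_B|h''|$ by a constant times the average of $|h''|$ over $2B$. Jensen's inequality then gives $\overline{\exp(2s\max_B|h''|)}\le2r^{-Cs^2}$.

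Let $n\approx3r/\epsilon$ be the side of $3B$ in sites. Then $f_M-f_{n^2}\le2Q\ln r+C\ln\ln(1/r)+C$, and
\[
\ln\|1_B\|\le(f_M-f_{n^2})+(f_{n^2}-F_n)+\max_B|h''|.
\]
Eq.~\eqref{eq:tail} and the Cauchy--Schwarz inequality give \eqref{eq:box}.

At distance of order $r$ from $z_j$ we have $e^{-U}\le Cr^{-4a_j}$. Split the disc of radius $\delta$ around $z_j$ into dyadic annuli. Since $s\le1$,
\[
\overline{\|e^{-U}1_{\rm disc}\|^s}\le C_s\sum_{r=2^{-k}\le2\delta}r^{(2Q-4a_j)s-Cs^2}.
\]
As $a_j<Q/2$, the exponent is positive for small $s$. So the bound vanishes as $\delta\to0$, uniformly in $M$.

Let $N_\delta$ be the $\delta$-neighbourhood of the cut. For $\beta<\infty$, translation invariance gives $\overline{\|1_{N_\delta}\|^\beta/\|1\|^\beta}=O(\delta)$. Also $\|1\|$ is bounded in probability by \eqref{eq:box}. Hence $\|1_{N_\delta}\|\to0$ in probability as $M\to\infty$ and then $\delta\to0$. The same holds for $\beta=\infty$, because that norm is at most a constant times the norm for $\beta=2$.

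By the triangle inequality we may thus discard the discs and $N_\delta$. On the continuum side the truncation is removed by monotone convergence, since by \eqref{eq:unif} the cut and the points $z_j$ carry no mass. We conclude that for every continuous $g\ge0$ on the torus,
\begin{equation}
\overline{\exp\left(-\|ge^{-U}\|^\beta\right)}\;\longrightarrow\;\overline{\exp\left(-\M^U(g^b)\right)}. \label{eq:laplaceU}
\end{equation}
The same bounds show that $\M^U(1)$ is finite. It is positive because the chaos has full support. So $F-f_M$ converges in law, and it has a uniform exponential lower tail.

\subsubsection*{A.4 Proof of Eq.~\eqref{eq:main}}

For the upper tail we use an argument from \cite{PV}. The set $\{\phi:F-f_M\ge t\}$ is convex, and $F$ is concave. By Ehrhard's inequality \cite{Ehrhard}, the function $t\mapsto\Phi^{-1}(\mathrm{Prob}(F-f_M\ge t))$ is therefore concave, where $\Phi$ is the normal distribution function. By tightness there is a $t_0$, independent of $M$, such that this function is at least $1$ at $-t_0$ and at most $-1$ at $t_0$. It is then at most $-t/t_0$ for $t\ge t_0$. So the upper tail is uniformly Gaussian. All moments of $F-f_M$ converge, and so does the left side of \eqref{eq:main}.

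Let $\beta<\infty$. By \eqref{eq:laplaceU}, the measure $\sum_ze^{\beta(f_M-\phi-U)}\delta_z$ converges in law to a measure $\nu$ with
\[
\overline{e^{-\nu(g)}}=\overline{e^{-\M^U(g^{b/\beta})}}.
\]
The limit in \eqref{eq:main} is $\overline{\nu(1)^{-n-A/\beta}\prod_i\nu(g_i)}$. By Euler's integral for the Gamma function, it equals
\[
\frac{\beta}{\Gamma(n+A/\beta)}\int\dif\varphi_0\,e^{-A\varphi_0}\,(-1)^n\partial_{s_1}\cdots\partial_{s_n}\overline{\exp\Big[-e^{-\beta\varphi_0}\,\nu\Big(1+\sum_is_ig_i\Big)\Big]}\,\bigg|_{s=0}.
\]
The average is $\overline{e^{-\Psi}}$, with $\Psi=e^{-b\varphi_0}\M^U\big((1+\sum_is_ig_i)^{b/\beta}\big)$. The chain rule gives
\[
(-1)^n\partial_{s_1}\cdots\partial_{s_n}e^{-\Psi}=e^{-\Psi}\sum_\Pi\prod_{B\in\Pi}(-1)^{|B|-1}\partial_B\Psi,
\]
where $\partial_B=\prod_{i\in B}\partial_{s_i}$. At $s=0$ the factor for a block $B$ is $d_{|B|}\,e^{-b\varphi_0}\M^U(\prod_{i\in B}g_i)$. Comparing with \eqref{eq:corr} proves \eqref{eq:main}.

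Let $\beta=\infty$. Eq.~\eqref{eq:laplaceU} says that the minima of $\phi+U-f_M-\ln g$ converge jointly to those over a Poisson process of intensity $\M^U(\dif z)\,e^E\dif E$. This process has a unique lowest point. Given $\M^U$, its position has law $\M^U/\M^U(1)$, and $e^E$ is an independent exponential variable of rate $\M^U(1)$. The limit is therefore $\Gamma(1+A)\,\overline{\M^U(1)^{-1-A}\M^U(\prod_ig_i)}$. This is the $\beta\to\infty$ limit of the right side of \eqref{eq:main}.

The relation $A=\sum_ja_j$ was used only to interpret \eqref{eq:corr} as an LFT correlation function. In particular, for $U=0$ and any $a\ge0$,
\begin{equation}
\Gamma(1+aT)\lim_{M\to\infty}\overline{e^{a(F-f_M)}}=\Gamma(1+a/b)\,\overline{\Zc^{-a/b}},\qquad\Zc=\M_b(1). \label{eq:free}
\end{equation}
The tail bounds at $\beta=b$ also show that $|\ln\Zc|$ has a finite exponential moment.

\subsubsection*{A.5 The plane}

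As in \cite{Cao}, take a periodic square of side $R$ centred at $0$, with $U=\sum_j4a_j\ln\max(|z-z_j|,\epsilon)$. Let $\epsilon\to0$ first and then $R\to\infty$. Sections A.2--A.4 used only the logarithmic bound on $U$ near the $z_j$ and its convergence away from them and from the cut. So they give the first limit. For $A=0$ the result is a bounded continuous function of the normalised measure $\M^U/\M^U(1)$. It remains to show that this measure converges in law as $R\to\infty$.

Subtract from $\phi$ its average on the unit circle, which does not change the normalised measure. By \eqref{eq:K}, in any fixed disc the harmonic part of the field converges in law to that of the whole-plane GFF. Hence $\M^U$ converges in law there.

An annulus of radius $r\ge1$ is covered by a bounded number of squares of side proportional to $r$. On each, the Dirichlet chaos has the law of $r^{2bQ}$ times a fixed variable, whose small moments are finite by \eqref{eq:tail}. The harmonic part has variance at most $C(1+\ln r)$. As in A.3, for large $r$ and small $s$,
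\[
\overline{\M^U(\text{annulus})^{s/b}}\le C_s\,r^{(2Q-4\sum_ja_j)s+Cs^2},
\]
uniformly in $R$. Since $\sum_ja_j>Q/2$, this is summable over dyadic $r$. So the normalised measure converges to that of the whole-plane field. For that field, \eqref{eq:corr} with $A=0$ is the sphere correlation function with charge $Q-\sum_ja_j$ at infinity, up to a factor independent of the $g_i$ \cite{DKRV,Cao}.

\subsection*{B. Conformal bootstrap on the torus}

\subsubsection*{B.1 The case $b<1$}

Put $x_{rs}=rb+s/b$. Let $H_P(q)$ be the torus one-point Virasoro block with external dimension $a(Q-a)$ and internal dimension $(Q^2+P^2)/4$, normalised to $1$ at $q=0$ and multiplied by $\prod_{n\ge1}(1-q^n)$. As a power series in $q$ it obeys Zamolodchikov's recursion \cite{HJS,GRSS}:
\begin{equation}
H_P=1+\sum_{m,n\ge1}\frac{q^{mn}R_{mn}}{P^2+x_{mn}^2}\,H_{ix_{-m,n}},\qquad R_{mn}=-2a\,x_{mn}\prod_{(r,s)\in I_{mn}}\Big(1-\frac a{x_{rs}}\Big). \label{eq:rec}
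\end{equation}
Here $I_{mn}$ is the set of integer pairs $(r,s)\ne(0,0)$ with $-m<r\le m$ and $-n<s\le n$.

The torus theorem of \cite{GKRV} holds for $b<1$ and $0<a<Q/2$ (their $\gamma=2b$, $\alpha=2a$). It says that the one-point function on the torus with periods $2\pi$ and $2\pi\tau$, including its free-field factor, is a numerical constant times
\begin{equation}
|\eta|^{-2}\int_0^\infty\dif P\,e^{-\pi yP^2}\,|H_P(q)|^2\,\frac{\Upsilon_b'(0)\,\Upsilon_b(2a)\,\Upsilon_b(iP)\,\Upsilon_b(-iP)}{\Upsilon_b(a)^2\,\Upsilon_b(a+iP)\,\Upsilon_b(a-iP)}. \label{eq:GKRV}
\end{equation}
The fraction is the DOZZ constant \cite{KRV}. We used $\Upsilon_b(Q-x)=\Upsilon_b(x)$, and the choice $\mu=\mu_b$ makes its $\mu$-dependent prefactor equal to one. In terms of $J$, \eqref{eq:GKRV} equals $(a\sqrt y\,|\eta|^2)^{-1}\,\E[P^2J/(P^2+a^2)]$.

On the other hand, \eqref{eq:corr} gives
\begin{equation}
S(a)=\Gamma(1+a/b)\,\overline{\Zc_a^{-a/b}},\qquad\Zc_a=\M_b(e^{abK}). \label{eq:Sprob}
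\end{equation}
The torus of \cite{GKRV} is ours dilated by $2\pi\sqrt y$, which multiplies the chaos by $(4\pi^2y)^{bQ}$. By \eqref{eq:K}, the regular part of the covariance there is $-8\ln|\eta|$, so the self-contraction of $\V_a$ is $|\eta|^{-4a^2}$. The free boson partition function is proportional to $1/(\sqrt y\,|\eta|^2)$. The same one-point function is thus proportional to
\[
(a\sqrt y\,|\eta|^2)^{-1}\,|\eta|^{-4a^2}\,(4\pi^2y)^{-aQ}\,S(a).
\]
This proves \eqref{eq:S} up to a numerical constant. The constant is one, because $S(a)\to1$ as $a\to0$, and so does the right side of \eqref{eq:S} by the bound \eqref{eq:Jbound} below.

\subsubsection*{B.2 A uniform bound on the block}

Convergence of the block for almost every $P$ is proved in \cite{GKRV}; see also \cite{GRSS,LeFloch}. We need a uniform statement that includes $b=1$, where individual terms of \eqref{eq:rec} are infinite.

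\emph{Fix $q$ with $|q|<1$ and $b_0\in(0,1)$. There is an $a_0>0$ such that the series $H_P(q)=\sum_Nh_Nq^N$ converges and is bounded, uniformly for complex $|a|\le a_0$, real $P$ and $b\in[b_0,1]$.}

The idea is to estimate $h_N$ at complex $b$, and to return to real $b$ by subharmonicity. By the definition of the block, $h_N$ is a polynomial in the dimensions and the central charge, divided by Kac determinants. These vanish only when $P^2+x_{mn}^2=0$ for some $m,n\ge1$. So for real $P$, $h_N$ is holomorphic in the half-plane $\re b>0$.

Fix $b_*\in[b_0,1]$. Let $b=b_*\exp(\frac12e^{i\vartheta})$ and $\delta=|\sin\vartheta|>0$. Since $\operatorname{Im}(b\,x_{rs})=r\operatorname{Im}b^2$ and $|x_{0s}|=|s/b|$, we have $|x_{rs}|\ge\delta/C$ for all integer $(r,s)\ne(0,0)$. Hence
\[
|R_{mn}|\le C|a|\,mn\,(1+C|a|/\delta)^{4mn}.
\]
Iterate \eqref{eq:rec}. The first denominator satisfies $|P^2+x_{mn}^2|\ge(\re x_{mn})^2\ge1/C$. Each later one has the form
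\[
x_{kl}^2-x_{-m,n}^2=x_{k+m,l-n}\;x_{k-m,l+n},\qquad k,l,m,n\ge1,
\]
and has modulus at least $\delta^2/C$. So $\sum_N|h_N|\rho^N\le\sum_{l\ge0}\Sigma(\rho)^l$, where
\[
\Sigma(\rho)=C|a|\,\delta^{-2}\sum_{m,n\ge1}mn\left[\rho\,(1+C|a|/\delta)^4\right]^{mn}.
\]
In particular, $|h_N|\le2\rho^{-N}$ whenever $\Sigma(\rho)\le\frac12$.

Fix $\rho_0\in(|q|,1)$. If $a_0$ is small and $\delta\ge a_0^{1/4}$, then $\Sigma(\rho_0)\le\frac12$. For every $\delta$ and every $|a|\le1$, we have $\Sigma(c_1\delta^6)\le\frac12$ with a fixed small $c_1$. Now $\ln|h_N|$ is subharmonic in $\ln b$, so its value at $b_*$ is at most its average over $\vartheta$:
\[
\ln|h_N(b_*)|\le\ln2+N\ln\frac1{\rho_0}+\frac N{2\pi}\int_{\delta<a_0^{1/4}}\ln\frac1{c_1\delta^6}\,\dif\vartheta.
\]
The last integral tends to zero with $a_0$. For small $a_0$ we get $|h_N(b_*)|\le2\rho_1^{-N}$ with some $\rho_1>|q|$, which proves the claim.

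The other factors of $J$ are simpler. The zeros $\zeta$ of $Y$ are the points $-x_{mn}$ with $m,n\ge0$ not both zero, and $x_{mn}$ with $m,n\ge1$. The product formula for $\Upsilon_b$ gives
\begin{equation}
(\ln Y)'''(x)=2\sum_\zeta(x-\zeta)^{-3}. \label{eq:Y3}
\end{equation}
This is bounded in the strip $|\re x|\le b_0/2$, so $|(\ln Y)'(x)|\le C(1+|x|^2)$ there. After decreasing $a_0$, the function $J$ is holomorphic in $a$, continuous in $(P,b)$, and
\begin{equation}
|J(a,P)|\le Ce^{\pi yP^2/2},\qquad|a|\le a_0,\quad b\in[b_0,1]. \label{eq:Jbound}
\end{equation}

\subsubsection*{B.3 The case $b=1$}

By \eqref{eq:Jbound}, the right side of \eqref{eq:S} is continuous as $b\uparrow1$. For the left side, write $\Zc_a=\Zc\,\widehat\M(e^{abK})$. For $a<\frac12$ the functions $e^{abK}$ are uniformly integrable on the torus. So \eqref{eq:unif} and A.1(b) show that $\Zc_a$ converges in probability to its value at $b=1$.

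It remains to check uniform integrability. Let $a_1=\min(a_0,\frac14)$. Eq.~\eqref{eq:S} shows that $\overline{\Zc_{a_1}^{-a_1/b}}$ stays bounded as $b\uparrow1$. By the Cauchy--Schwarz and Jensen inequalities and \eqref{eq:unif},
\[
\Big(\overline{\Zc^{-a_1/2b}}\Big)^2\le\overline{\Zc_{a_1}^{-a_1/b}}\;\Big(\int e^{a_1bK}\Big)^{a_1/b}\le C.
\]
Since $K$ is bounded below, $\Zc_a\ge\Zc/C$. So $\Zc_a^{-a/b}$ is uniformly integrable for $a<a_1/2$. This proves \eqref{eq:S} at $b=1$ for these $a$.

\subsection*{C. Mean and variance}

\subsubsection*{C.1 Removing the charge}

Let $b\le1$ and $\Xi=\ln\widehat\M(e^{abK})$, so that $\Zc_a=\Zc e^\Xi$. Jensen's inequality and $\ln x\le x-1$ give
\[
-Ca\le ab\,\widehat\M(K)\le\Xi\le\widehat\M(e^{abK}-1).
\]
With \eqref{eq:unif} and $\int K=0$, this yields $0\le\overline\Xi\le Ca^2$ and $\overline{\Xi^4}\le Ca^4$. Also $\overline{(\Zc^{-a/b}-1)^2}\le Ca^2$, because $|\ln\Zc|$ has an exponential moment. Expanding $e^{-a\Xi/b}$, we find
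\[
\overline{\Zc_a^{-a/b}}-\overline{\Zc^{-a/b}}=-\frac ab\left[\overline\Xi+\overline{(\Zc^{-a/b}-1)\,\Xi}\right]+O(a^4)=O(a^3).
\]
By \eqref{eq:free} and \eqref{eq:Sprob}, $\Gamma(1+aT)\lim\overline{e^{a(F-f_M)}}=S(a)+O(a^3)$. Write $\ln S(a)=s_1a+\frac12s_2a^2+o(a^2)$. Since the moments of $F-f_M$ converge,
\begin{equation}
\lim\,(\overline F-f_M)=s_1+\gamma_ET,\qquad\lim\Var F=s_2-\pi^2T^2/6. \label{eq:cumulants}
\end{equation}

\subsubsection*{C.2 Expansion at zero charge}

By \eqref{eq:Jbound} and Cauchy's estimates, $J=1+aj_1+\frac12a^2(j_2+j_1^2)+O(a^3e^{\pi yP^2/2})$. Write $P^2/(P^2+a^2)=1-a^2/(P^2+a^2)$. We have
\[
\E\,\frac{a^2}{P^2+a^2}=\pi a\sqrt y\,e^{\pi ya^2}\operatorname{erfc}(a\sqrt{\pi y})=\pi\sqrt y\,a-2\pi y\,a^2+O(a^3).
\]
Also $\E[a\,j_1/(P^2+a^2)]\to\pi\sqrt y\,j_1(0)$, because $a/(P^2+a^2)\to\pi\delta(P)$. Hence
\[
\E\Big[\frac{P^2J}{P^2+a^2}\Big]=1+a\left(\E j_1-\pi\sqrt y\right)+\frac{a^2}2\left(\E[j_2+j_1^2]+4\pi y-2\pi\sqrt y\,j_1(0)\right)+o(a^2).
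\]
Take the logarithm of \eqref{eq:S}. Its $a^2$ term, inserted in \eqref{eq:cumulants}, is \eqref{eq:var}. Its linear term is
\begin{equation}
s_1=Q\ln(4\pi^2y)-\pi\sqrt y+\E j_1. \label{eq:s1}
\end{equation}

We now compute $j_1$ and $j_2$. Let $w(x)=2x/(P^2+x^2)$. Since $R_{mn}=O(a)$, two iterations of \eqref{eq:rec} give $H=1+aH_1+a^2H_2+O(a^3)$, with
\begin{align*}
H_1&=-\sum_{m,n\ge1}q^{mn}\,w(x_{mn}),\\
H_2&=\sum_{m,n\ge1}q^{mn}\,w(x_{mn})\bigg[\sum_{(r,s)\in I_{mn}}\frac1{x_{rs}}+\sum_{k,l\ge1}q^{kl}\Big(\frac1{x_{k+m,l-n}}+\frac1{x_{k-m,l+n}}\Big)\bigg].
\end{align*}
These are power series in $q$, convergent by B.2. Each coefficient is regular in $b$, so the apparent poles at rational $b^2$ cancel. At $b=1$, expanding in $\ln b$ shows that each singular term $w(x_{mn})/x_{r,-r}$ is to be replaced by $(m-n)\,w'(m+n)/(2r)$.

The two shift relations of $\Upsilon_b$, with $\Upsilon_b(-x)=\Upsilon_b(Q+x)$, give
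\[
\frac{Y(-x)}{Y(x)}=b^{2x(1/b-b)}\,\frac{\Gamma(1+x/b)\,\Gamma(1+bx)}{\Gamma(1-x/b)\,\Gamma(1-bx)}.
\]
Let $\psi=\Gamma'/\Gamma$. The logarithmic derivative at $x=iP$ yields
\begin{equation}
j_1=\lambda_b+\lambda_{1/b}+2\re H_1,\qquad\lambda_b=\frac2b\Big[\ln b+\re\psi\Big(1+\frac{iP}b\Big)\Big]=\lim_{N\to\infty}\Big[\frac2b\ln(Nb)-\sum_{m=1}^Nw(mb)\Big]. \label{eq:j1}
\end{equation}
The $Y$ factors contribute $2(\ln Y)''(0)-2\re(\ln Y)''(iP)$ to $j_2$. Integrating \eqref{eq:Y3} gives
\begin{equation}
j_2=-2\sum_\zeta\frac{P^2(3\zeta^2+P^2)}{\zeta^2(\zeta^2+P^2)^2}+2\re\left(2H_2-H_1^2\right). \label{eq:j2}
\end{equation}
At $b=1$, $|\zeta|$ takes each value $k=1,2,\dots$ with multiplicity $2k$.

\subsubsection*{C.3 Resummation into the theta function}

Let $\omega(\dif t)=b\,\dif t/(b^2+t)$ on $(0,\infty)$, and let $e_{mn}(t)=\sqrt{y/t}\;e^{-\pi y(m^2t+n^2/t)}$. Poisson summation in $n$ gives
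\begin{equation}
\theta_\tau(t)=\sum_{m,n\in\mathbb Z}e^{2\pi imn\re\tau}\,e_{mn}(t). \label{eq:poisson}
\end{equation}
For real $m,n\ge0$, not both zero, we have
\begin{equation}
2\int e_{mn}\,\dif\omega=e^{-2\pi ymn}\;\E\,w(x_{mn}). \label{eq:key}
\end{equation}
Indeed, put $u=mb\sqrt{\pi y}$ and $v=n\sqrt{\pi y}/b$. By the Gaussian integral used in C.2, the right side is $2\pi\sqrt y\,e^{u^2+v^2}\operatorname{erfc}(u+v)$. With $t=b^2\xi^2$, the left side is $4\sqrt y\,I$, where
\[
I=\int_0^\infty\frac{e^{-u^2\xi^2-v^2/\xi^2}}{1+\xi^2}\,\dif\xi.
\]
Now $\partial_u(e^{-u^2}I)=-\sqrt\pi\,e^{-u^2-2uv}$. Integrating from $u$ to $\infty$ gives $I=\frac\pi2e^{u^2+v^2}\operatorname{erfc}(u+v)$, which proves \eqref{eq:key}.

We integrate $\theta_\tau-1-1/t$ against $\omega$, splitting \eqref{eq:poisson} into four groups of terms.
\begin{itemize}
\item The term $m=n=0$ gives $\pi\sqrt y$.
\item The terms with $mn\ne0$ are absolutely summable by \eqref{eq:key}. They give $2\sum_{m,n\ge1}\re(q^{mn})\,\E\,w(x_{mn})=-2\,\E\re H_1$.
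\item The terms with $n=0$, $m\ne0$ are combined with $-1/t=-\int_{\mathbb R}e_{m0}\,\dif m$. Truncate both the sum and the integral at $|m|\le N$. Their difference is at most $2\sqrt{y/t}$ in modulus, which is $\omega$-integrable. So by \eqref{eq:key} and \eqref{eq:j1} this group gives
\[
\lim_{N\to\infty}\E\Big[\sum_{m=1}^Nw(mb)-\frac1b\ln\Big(1+\frac{N^2b^2}{P^2}\Big)\Big]=-\E\lambda_b+\frac1b\,\E\ln P^2.
\]
\item The terms with $m=0$, $n\ne0$ are combined with $-1=-\int_{\mathbb R}e_{0n}\,\dif n$. In the same way they give $-\E\lambda_{1/b}+b\,\E\ln P^2$.
\end{itemize}
Since $\E\ln P^2=-\gamma_E-\ln(4\pi y)$, the total is
\[
\int\Big[\theta_\tau-1-\frac1t\Big]\dif\omega=\pi\sqrt y-\E j_1-Q\left(\gamma_E+\ln4\pi y\right).
\]
By \eqref{eq:s1}, the right side equals $Q(\ln\pi-\gamma_E)-s_1$. Together with \eqref{eq:cumulants}, this proves \eqref{eq:mean}.

\end{document}
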